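# The Mott gap and the vanishing of the current response for strongly interacting lattice fermions in any dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider lattice fermions at integer filling in any dimension. The on-site repulsion $U$ is large compared with the strength $J$ of all other terms, which have finite range and conserve charge but are otherwise arbitrary. The main example is the half-filled Hubbard model, with or without a magnetic field. We prove that these systems have a charge gap uniformly in the volume, equal to $U+\mathcal O(J)$ for the Hubbard model, and that the density deviates from its integer value by at most a thermally activated amount. In a constant electric field of strength $\varepsilon$ we construct an almost-stationary state whose longitudinal and Hall current densities are $\mathcal O(e^{-\mathrm{const}/\sqrt{|\varepsilon|}})$. We also verify Kohn's criterion for an insulator.

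No spectral gap is assumed, and nothing needs to be known about the state of the spins. The main tool is optimal transport between positive and negative charges, which for the current response also gives a substitute for the off-diagonal position operator of the gapped theory.

## 1 Introduction

A half-filled band is expected to stop conducting once the on-site repulsion is large compared with the hopping. In one dimension the exact solution of the Hubbard model confirms this [13]. In higher dimensions we know of no proof, even for arbitrarily large repulsion. The obstacle is the spin. Without hopping the ground state is exponentially degenerate, and with hopping no gap above a unique ground state can be expected [7]. In this paper we prove that such systems are insulators regardless of what the spins do.

We first state the results informally for the Hubbard Hamiltonian
$$
H=\sum_{x\ne y}\sum_{\alpha=\uparrow,\downarrow}t_{xy}\,a^*_{x\alpha}a_{y\alpha}+\frac U2\sum_{x\in\Lambda}(n_x-1)^2 . \tag{1.1}
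$$
Here $\Lambda$ is a finite subset of $\mathbb Z^d$ or a discrete torus, and $(t_{xy})$ is any Hermitian matrix of finite range. Put $J:=2\sup_x\sum_y|t_{xy}|$, and let $E(N)$ be the lowest energy with $N$ particles. There is a constant $C$, depending only on $d$ and the range, such that for $U\ge CJ$
$$
U-CJ\;\le\;E(|\Lambda|+1)+E(|\Lambda|-1)-2E(|\Lambda|)\;\le\;U+CJ . \tag{1.2}
$$
At chemical potential $\mu$ and any inverse temperature $\beta$, the density differs from $1$ by at most $4e\cdot e^{-\beta(U/2-|\mu|-CJ)}$.

We then apply a constant electric field of strength $\varepsilon$, so that the voltage across the sample may exceed (1.2) by any factor. We construct a non-equilibrium almost-stationary state (NEASS) whose energy density is within $\mathcal O(\varepsilon)$ of that of the ground state. In this state every component of the current satisfies
$$
|\Lambda|^{-1}\,|\langle\mathcal J_j\rangle|\;\le\;CJ\,e^{-\sqrt{U/|\varepsilon|}/C},\qquad j=1,\dots,d. \tag{1.3}
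$$
This includes the Hall current in the presence of a magnetic field.

For (1.3) we adapt the argument by which Wesle, Marcelli, Miyao, Monaco and Teufel [21] compute the current in the NEASS [18] of a gapped system. They replace the unbounded position operator $X_j$ by its off-diagonal part $X_j^{\mathrm{OD}}$, a sum of bounded local terms whose commutators have the same expectations. Stationarity then reduces the current to $\varepsilon$ times the expectation of $\mathrm i[X_j^{\mathrm{OD}},X_1^{\mathrm{OD}}]$. We follow this scheme, but cannot use their construction of $X_j^{\mathrm{OD}}$, which rests on the spectral gap. Instead we pair doubly occupied sites with empty sites by optimal transport, and let $Y_j$ be the total dipole moment of the pairs that are not too long. The operators $Y_j$ commute with each other, so the double commutator vanishes identically.

The work lies in showing that the pairs are short, and the same estimate gives (1.2). The ground state contains a positive density of virtual pairs. To extract the energy of one surplus particle, we must find it among them by a rule that almost all hopping processes leave unchanged. We obtain such a rule from the second difference of the optimal transport cost, for a strictly concave cost function.

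We now comment on earlier work; see [12] for a survey of rigorous results on (1.1).

- For the half-filled bipartite model, Kubo and Kishi [11] proved that the charge susceptibility is bounded. This does not give a gap.
- Convergent expansions apply when the degeneracy is absent or lifted by a classical effective interaction, as for lattice bosons [5] and models of Falicov–Kimball type [3]. They also apply when the temperature is high enough to disorder the spins [19].
- The expansion in $J/U$ [14], in its rigorous form [1], yields an almost conserved number of doubly occupied sites. Its error is very small per site but proportional to the volume, so it cannot resolve a single particle.
- The results on the current response in [21, 15], and on the insensitivity to boundary conditions in [20], rely on a spectral gap.

Several ideas that we use are old. The binding of doubly occupied to empty sites appears in Kohn's theory [10] and in variational wave functions [9]. Pairing defects by minimal matchings is familiar from quantum error correction [4]. Concave transport costs were studied in [6], and residual graphs are standard in the theory of network flows [2]. Erasing a cluster to lower the energy is Peierls' argument. What we believe to be new is the selection rule of Definition 2.2, its properties in Lemma 2.3, and their consequences.

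The paper is organized as follows. Section 2 introduces optimal flows. Section 3 defines the model and states the basic energy estimate. Section 4 constructs the operators $Y_j$. Section 5 contains the main results, each followed by its short proof. The lemmas and the energy estimate are proved in the appendices.

## 2 Mathematical setup

### 2.1 Basic notions

Let $\Lambda$ be a finite subset of $\mathbb Z^d$ or a torus $(\mathbb Z/L\mathbb Z)^d$, with the $\ell^\infty$-distance $|x-y|$. We work on the fermionic Fock space with $m$ modes per site, and *basis vector* always refers to the occupation number basis.

The *charge* $q_x$ is an integer-valued function of the occupation numbers at $x$. We assume that $|q_x|\le m$ and that $q_x$ vanishes on at least one occupation pattern. The main example is $q_x=n_x-\nu$ with $\nu\in\{0,\dots,m\}$. We put $Q:=\sum_xq_x$ and call an operator *gauge-invariant* if it is even and commutes with $Q$.

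A *configuration* is a map $c:\Lambda\to\mathbb Z$. It is *neutral* if $\sum_xc(x)=0$. We write $\|c\|_1=\sum_x|c(x)|$, and $\mathbf 1_x$ for the unit charge at $x$. Each basis vector has a configuration, given by the values of the $q_x$. A function of configurations therefore defines a diagonal operator, which we denote by the same symbol.

Constants $C$ depend only on $d$, $m$ and the interaction range $R\ge1$. They may change from line to line.

### 2.2 Optimal flows

Put $w(x,x):=0$, and for $x\neq y$
$$
w(x,y)=w(y,x):=|x-y|^{1/2}+\eta_{xy},\qquad 0<\eta_{xy}<\tfrac1{20}.
$$
We choose the $\eta_{xy}$ so that the values of $w$ on unordered pairs are linearly independent over $\mathbb Q$. Their only purpose is to break ties. There is a constant $K=K(d)\geq 1$ with $\sum_x e^{-w(x,y)/4}\le K$ for all $y$.

We add to $\Lambda$ a vertex $*$, the *reservoir*, with $\mathbf 1_*:=0$. *Reservoir costs* are two functions $f_\pm:\Lambda\to(0,\infty)$ with $|f_\pm(x)-f_\pm(y)|\le\frac12w(x,y)$. Given these, set
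$$
w(*,x):=f_+(x),\qquad w(x,*):=f_-(x),\qquad w(*,*):=0,\qquad z_f:=\sum_{x\in\Lambda}e^{-f_+(x)-f_-(x)} .
$$

Detours are strictly penalized. For $b\in\Lambda$ and vertices $y,z\ne b$, not both equal to $*$,
$$
w(y,b)+w(b,z)-w(y,z)\;\ge\;\tfrac12\min\{w(b,p):p\in\{y,z\}\cap\Lambda\}. \tag{2.1}
$$
For $y,z\in\Lambda$ this follows from $\sqrt u+\sqrt v-\sqrt{u+v}\ge(2-\sqrt2)\sqrt u$ for $1\le u\le v$, together with $(2-\sqrt2)\sqrt u-\frac1{20}\ge\frac12(\sqrt u+\frac1{20})$. If one of $y,z$ is $*$, it follows from the condition on $f_\pm$. For $y=z=*$ the left side equals $f_+(b)+f_-(b)>0$. In particular, $w$ is a metric on $\Lambda$.

A *flow* for $c$ is a finite multiset $F$ of arcs $x\to y$ between distinct vertices of $\Lambda\cup\{*\}$ such that $\sum_F(\mathbf 1_y-\mathbf 1_x)=c$. Its cost is $\sum_Fw(x,y)$. We write $W(c)$ for the minimal cost and call the minimizers *optimal*.

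The *residual graph* of $F$ has two kinds of arcs:

- a forward arc $x\to y$ of length $w(x,y)$ for all $x\neq y$;
- a backward arc $y\to x$ of length $-w(x,y)$ for each arc $x\to y$ of $F$.

To *augment* $F$ along a simple path or cycle means to add its forward arcs to $F$, and to delete one copy of the arc of $F$ that corresponds to each of its backward arcs.

**Lemma 2.1.** *Let $F$ be optimal for $c$.*

1. *A site $x\in\Lambda$ lies on exactly $|c(x)|$ arcs of $F$. They are all incoming if $c(x)>0$ and all outgoing if $c(x)<0$.*
2. *The residual graph has no closed walk of negative length. The shortest distance from $x$ to $y$ in it is*
$$
\ell_c(x,y)=W(c+\mathbf 1_y-\mathbf 1_x)-W(c).
$$
*Augmenting $F$ along a shortest simple path gives an optimal flow for $c+\mathbf 1_y-\mathbf 1_x$.*

**Definition 2.2.** The *slack* of a vertex $x$ is
$$
D_c(x):=\ell_c(*,x)+\ell_c(x,*)=W(c+\mathbf 1_x)+W(c-\mathbf 1_x)-2W(c)\;\ge0 .
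$$
It is the length of a shortest closed walk through $*$ and $x$. For $s\ge0$, let $\gamma_s(c)$ be the configuration that equals $c$ on $\{D_c\le s\}$ and vanishes elsewhere. Finally, put
$$
\mathcal N(c):=\int_0^\infty e^{-s}\|\gamma_s(c)\|_1\,ds=\sum_{x\in\Lambda}|c(x)|\,e^{-D_c(x)} .
$$

For example, let $f_\pm\equiv M$ be large. An unpaired charge then has slack $0$, while a single pair at $x,y$ has slack $2M-w(x,y)$. So $\mathcal N$ counts unpaired charges and nearly ignores short pairs.

**Lemma 2.3.** *For all reservoir costs and all configurations $c$ the following hold.*

1. *$D_c$ takes the same value at both ends of each arc of an optimal flow, and $\mathcal N(c)\ge|\sum_xc(x)|$.*
2. *$\sum_{x\in\Lambda}e^{-D_c(x)}\le K\,\mathcal N(c)+z_f$.*
3. *There is $\kappa=\kappa(d,m,R)$ with the following property. Let $\delta$ be neutral and supported in a set $Z$ of diameter at most $R$, with $|\delta|\le2m$. If $D_c>s+\kappa$ on $Z$, then $\{D_{c+\delta}\le s\}=\{D_c\le s\}$.*

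By part 3, only processes at sites of small slack can change $\gamma_s$. By part 2, such sites are on average not much more numerous than the charges in $\gamma_s$.

## 3 Model and assumptions

**Definition 3.1.** A *Mott Hamiltonian* with parameters $\Delta,J>0$ and range $R$ is an operator
$$
H=\sum_{x\in\Lambda}u_x(q_x)+V,\qquad V=\sum_{\operatorname{diam}Z\le R}V_Z .
$$
Here $u_x(0)=0$ and $u_x(k)\ge\Delta|k|$. Each $V_Z$ is self-adjoint, gauge-invariant and supported in $Z$, and $\sup_x\sum_{Z\ni x}\|V_Z\|\le J$.

The Hubbard Hamiltonian (1.1) is of this form with $q_x=n_x-1$ and $\Delta=U/2$. Adding a chemical potential or a disorder potential of size at most $|\mu|$ replaces $\Delta$ by $U/2-|\mu|$. The definition also covers several orbitals, spin–orbit coupling and exchange terms. The choice $q_x=n_{x\uparrow}-n_{x\downarrow}$ gives the attractive Hubbard model. No translation invariance is required.

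All our results rest on the following estimate. Let $\mathcal C$ be the set of configurations of all basis vectors, or of all neutral basis vectors. Let $\mathcal H_{\mathcal C}$ be the span of these vectors.

**Proposition 3.2.** *There is $C_0=C_0(d,m,R)$ such that the following holds. Fix reservoir costs, a function $h:\mathcal C\to\mathbb R$ and $\Delta'>0$. Assume that for all $c\in\mathcal C$ and $s\ge0$*
$$
c-\gamma_s(c)\in\mathcal C,\qquad h(c-\gamma_s(c))\le h(c)-\Delta'\|\gamma_s(c)\|_1 . \tag{3.1}
$$
*Let $H':=h+V$ on $\mathcal H_{\mathcal C}$, with lowest eigenvalue $E'$. Then*
$$
H'-E'\;\ge\;(\Delta'-C_0J)\,\mathcal N-C_0J\,z_f . \tag{3.2}
$$
*Moreover, in the Gibbs state of $H'$ at inverse temperature $\beta$, the number $n:=\langle\mathcal N\rangle_\beta/|\Lambda|$ satisfies*
$$
(\Delta'-C_0J)\,n\;\le\;\beta^{-1}n\log(e2^m/n)+C_0J\,z_f/|\Lambda| . \tag{3.3}
$$

## 4 The polarization operator

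In this section $\Lambda$ is a torus of side $L>3R$, and $H$ is a Mott Hamiltonian with $\Delta\ge4C_0J$. We write $y-x$ for a shortest displacement vector from $x$ to $y$.

If $Z$ has diameter $\rho<L/3$ and $o\in Z$, put $X_j^Z:=\sum_{x\in Z}(x-o)_j\,q_x$. For gauge-invariant $A$ supported in $Z$, the commutator $[X_j,A]:=[X^Z_j,A]$ does not depend on $o$. The current operator is
$$
\mathcal J_j:=\sum_Z\mathrm i[V_Z,X_j^Z].
$$

Call reservoir costs *prohibitive* if $f_-(x)+f_+(y)>w(x,y)$ for all $x,y\in\Lambda$. An optimal flow for a neutral $c$ then avoids $*$, since two arcs $x\to*\to y$ could be shortcut. It is also unique: its cost determines the unoriented arcs with their multiplicities, and Lemma 2.1(1) determines their orientations. We denote it by $F(c)$. Neither $F(c)$ nor the restriction of $\ell_c$ to $\Lambda\times\Lambda$ depends on the choice of prohibitive costs.

**Definition 4.1.** For an integer $1\le r<L/2$ and neutral $c$, the *polarization* is
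$$
Y_j(c):=\sum_{(x\to y)\in F(c),\ |x-y|\le r}(y-x)_j .
$$

For the next two lemmas, let $|\varepsilon|r\le\Delta$. Let $\psi$ be a normalized ground state of $H+\varepsilon Y_1$ on the subspace $\{Q=0\}$, with expectation $\langle\cdot\rangle_\psi$. The first lemma says that the charges are bound.

**Lemma 4.2.** *For every $o\in\Lambda$,*
$$
\Big\langle\sum_{x\in\operatorname{supp}c}e^{w(o,x)/4}\big(e^{-\ell_c(o,x)}+e^{-\ell_c(x,o)}\big)\Big\rangle_\psi\le2K .
$$
*In particular, $|\langle Y_j\rangle_\psi|\le C|\Lambda|$.*

The second lemma says that $Y_j$ can replace $X_j$ in commutators. It plays the role of the off-diagonal property in [21].

**Lemma 4.3.** *Let $Z$ have diameter $\rho<L/3$. For neutral $\delta$ supported in $Z$ with $|\delta|\le2m$, put*
$$
g_{j,\delta}(c):=Y_j(c+\delta)-Y_j(c)-X_j^Z(\delta).
$$
*Then*
$$
\sum_\delta\|g_{j,\delta}\,\psi\|\le\tau(\rho,r):=\exp\!\big(C(1+\rho)^{d+1/2}-\sqrt r/16\big). \tag{4.1}
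$$
*Consequently, for every gauge-invariant $A$ supported in $Z$,*
$$
\big\|\big([Y_j,A]-[X_j,A]\big)\psi\big\|\le\tau(\rho,r)\,\|A\| . \tag{4.2}
$$

## 5 Main results

**Theorem 5.1 (Mott gap).** *Let $H$ be a Mott Hamiltonian with $\Delta>C_0J$, and let $E_0$ be its lowest eigenvalue on Fock space. Then*
$$
H-E_0\;\ge\;(\Delta-C_0J)\,|Q| . \tag{5.1}
$$
*In particular, every ground state is neutral. For every $\beta>0$, the Gibbs state on Fock space satisfies*
$$
|\Lambda|^{-1}\langle|Q|\rangle_\beta\;\le\;e2^m\,e^{-\beta(\Delta-C_0J)} . \tag{5.2}
$$

*Proof.* Apply Proposition 3.2 on the whole Fock space, with $h(c)=\sum_xu_x(c(x))$, $\Delta'=\Delta$ and $f_\pm\equiv M$. By Lemma 2.3(1) we have $\mathcal N\ge|Q|$ for every $M$, while $z_f=|\Lambda|e^{-2M}$. Letting $M\to\infty$ in (3.2) gives (5.1).

For (5.2) we may assume that $n_0:=\langle|Q|\rangle_\beta/|\Lambda|$ is positive. Dividing (3.3) by $n\ge n_0$ gives
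$$
\Delta-C_0J\le\beta^{-1}\log(e2^m/n_0)+C_0Je^{-2M}/n_0 .
$$
Now let $M\to\infty$. ∎

**Corollary 5.2.** *For the Hubbard Hamiltonian (1.1) with $U>2C_0J$,*
$$
\tfrac U2-C_0J\le E(|\Lambda|\pm1)-E(|\Lambda|)\le\tfrac U2+3J .
$$

*Proof.* The lower bound is (5.1). For the upper bound, let $\psi_0$ be a ground state. Since it has $|\Lambda|$ particles, there are $x,\alpha$ such that $\phi:=a^*_{x\alpha}\psi_0$ satisfies $\|\phi\|^2\ge\frac12$. Then
$$
\langle\phi,(H-E_0)\phi\rangle=\langle\phi,[H,a^*_{x\alpha}]\psi_0\rangle\le\tfrac U2\|\phi\|^2+2J\|\phi\|\le\big(\tfrac U2+3J\big)\|\phi\|^2 .
$$
Removing a particle is treated in the same way. ∎

**Theorem 5.3 (Current response).** *Let $H$ be a Mott Hamiltonian on the torus with $\Delta\ge4C_0J$. Let $0<|\varepsilon|\le\Delta$, put $r:=\lfloor\Delta/|\varepsilon|\rfloor$, and assume $L>\max\{2r,3R\}$. Let $\psi_\varepsilon$ be any normalized ground state of $H+\varepsilon Y_1$ on $\{Q=0\}$, with expectation $\langle\cdot\rangle_\varepsilon$. Then:*

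1. *$0\le\langle H\rangle_\varepsilon-E_0\le C|\varepsilon||\Lambda|$.*
2. *The state is almost stationary for $H+\varepsilon X_1$. For every gauge-invariant $A$ whose support has diameter $\rho<L/3$,*
$$
\big|\big\langle[H,A]+\varepsilon[X_1,A]\big\rangle_\varepsilon\big|\le|\varepsilon|\,\tau(\rho,r)\,\|A\| .
$$
3. *For all $j=1,\dots,d$,*
$$
|\Lambda|^{-1}|\langle\mathcal J_j\rangle_\varepsilon|\le CJ\,e^{-\sqrt r/16}.
$$

*Proof.* A ground state $\psi_0$ of $H$ is neutral by Theorem 5.1. Using it as a trial state gives
$$
\langle H\rangle_\varepsilon\le E_0+\varepsilon\big(\langle Y_1\rangle_{\psi_0}-\langle Y_1\rangle_\varepsilon\big).
$$
Lemma 4.2 applies to both states and yields 1.

Since $\psi_\varepsilon$ is an eigenvector, $\langle[H+\varepsilon Y_1,A]\rangle_\varepsilon=0$. Together with (4.2) this gives 2.

For 3, apply (4.2) to each $V_Z$ and use $\sum_Z\|V_Z\|\le J|\Lambda|$ to get
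$$
\big|\langle\mathcal J_j\rangle_\varepsilon-\langle\mathrm i[V,Y_j]\rangle_\varepsilon\big|\le J|\Lambda|\,\tau(R,r).
$$
The on-site terms commute with $Y_j$, so
$$
\langle\mathrm i[V,Y_j]\rangle_\varepsilon=\langle\mathrm i[H+\varepsilon Y_1,Y_j]\rangle_\varepsilon-\varepsilon\langle\mathrm i[Y_1,Y_j]\rangle_\varepsilon .
$$
The first term vanishes by stationarity. The second is the double commutator, and it vanishes because $Y_1$ and $Y_j$ are both diagonal. ∎

**Remark 5.4.** All constants are independent of $\Lambda$, so the bounds pass to thermodynamic limits. In contrast to the gapped case, we do not prove that $\psi_\varepsilon$ is reached from the ground state by adiabatic switching of the field. That would require control of the gapless spin dynamics. We have not optimized $C_0$ or the exponent $1/2$, and our method says nothing about small $U$.

The next corollary is Kohn's criterion [10]. For $\theta\in[-\pi,\pi]^d$, let $H_\theta$ be obtained by replacing each $V_Z$ by $e^{\mathrm i\theta\cdot X^Z}V_Z\,e^{-\mathrm i\theta\cdot X^Z}$. This threads the fluxes $L\theta_j$ through the torus. Let $E_0(\theta)$ be the lowest eigenvalue of $H_\theta$.

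**Corollary 5.5.** *If $\Delta\ge4C_0J$ and $L>3R$, then $|E_0(\theta)-E_0(0)|\le CJe^{-\sqrt L/C}$ for all $\theta$.*

*Proof.* Take $\varepsilon=0$ and $r=\lfloor(L-1)/2\rfloor$, and let $\psi_0$ be a ground state of $H$. Write $V_Z=\sum_\delta V_{Z,\delta}$, where $V_{Z,\delta}$ changes the configuration by $\delta$. As explained in Appendix C, $\|V_{Z,\delta}\|\le\|V_Z\|$. On $\{Q=0\}$ we have
$$
e^{-\mathrm i\theta\cdot Y}H_\theta\, e^{\mathrm i\theta\cdot Y}-H=\sum_Z\sum_\delta V_{Z,\delta}\big(e^{-\mathrm i\sum_j\theta_jg_{j,\delta}}-1\big).
$$
By (4.1), the trial state $e^{\mathrm i\theta\cdot Y}\psi_0$ gives $E_0(\theta)\le E_0(0)+\pi dJL^d\tau(R,r)$. Since $H_\theta$ is a Mott Hamiltonian with the same parameters, the roles of $H$ and $H_\theta$ can be exchanged. ∎

The gap (5.1) also forces the one-particle density matrix and the superconducting pair correlations to decay exponentially.

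**Corollary 5.6.** *There is $C_1=C_1(d,m,R)$ such that the following holds if $\Delta\ge C_1J$. Let $A$ and $B$ have definite parity and definite non-zero charge, and be supported in sets $Z,Z'$ at distance $u\ge1$. Then every ground state satisfies*
$$
|\langle AB\rangle|\le C|Z|\,\|A\|\|B\|\,e^{-u/3}.
$$

*Proof.* We follow Hastings and Koma [8]. Put $G(t):=\langle[A,e^{\mathrm itH}Be^{-\mathrm itH}]_\pm\rangle$, with the anticommutator if both operators are odd. The Lieb–Robinson bound for fermions [16], applied in the interaction picture of the on-site terms, states that
$$
|G(t)|\le C|Z|\,\|A\|\|B\|\,e^{-u}(e^{v|t|}-1),\qquad v=CJ .
$$
Choose $C_1$ so that $\Delta-C_0J\ge v$. By (5.1),
$$
G(t)=\int e^{\mathrm it\lambda}d\mu_1(\lambda)\pm\int e^{-\mathrm it\lambda}d\mu_2(\lambda),
$$
where the measures are supported in $[v,\infty)$, have total variation at most $\|A\|\|B\|$, and $\mu_1(\mathbb R)=\langle AB\rangle$.

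For $\alpha>0$, the integral $\frac1{2\pi\mathrm i}\int e^{\mathrm it\lambda-\alpha t^2}(t-\mathrm i0)^{-1}dt$ differs from the Heaviside function of $\lambda$ by at most $e^{-\lambda^2/4\alpha}$. Since $G(0)=0$, it follows that
$$
|\langle AB\rangle|\le2\|A\|\|B\|e^{-v^2/4\alpha}+\int|G(t)|e^{-\alpha t^2}\frac{dt}{|t|}.
$$
For $\alpha=v^2/2u$ the right side is at most $C|Z|\|A\|\|B\|\sqrt u\,e^{-u/2}$. ∎

For the bipartite Hubbard model we can also treat linear response in the ground state itself.

**Corollary 5.7.** *In (1.1), let $\Lambda\subset\mathbb Z^d$ and $U\ge8C_0J$. Assume that $t_{xy}$ is real and connects only opposite sublattices of a bipartition of $\Lambda$. Let $\psi_0$ be a ground state and $X_j:=\sum_xx_jq_x$. Then the spectral measure of $H-E_0$ in the vector $X_j\psi_0$ is supported in $[U-2C_0J,\infty)$, and*
$$
\|X_j\psi_0\|^2\le C|\Lambda|J/U .
$$

Thus there is no optical absorption below $U-2C_0J$, and the localization length in the sense of [17] is bounded uniformly in the volume.

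*Proof.* We use the pseudospin symmetry [22]. Let $\eta_x^+:=\pm a^*_{x\uparrow}a^*_{x\downarrow}$, with the sign given by the sublattice. Put $\eta^-_x:=(\eta^+_x)^*$ and $\eta^\pm:=\sum_x\eta^\pm_x$. Then $\eta^\pm$ commute with $H$ and change $Q$ by $\pm2$, so $\eta^\pm\psi_0=0$ by (5.1).

Let $\phi:=X_j\psi_0$. The relations $[q_x,\eta_x^+]=2\eta_x^+$ and $[\eta^+_x,\eta^-_x]=q_x$ give $\eta^-\eta^+\phi=2\phi$. Hence $\phi$ has the same spectral measure as $\eta^+\phi/\sqrt2$. This vector has charge $2$, so (5.1) gives the first claim. The second follows from
$$
\langle\phi,(H-E_0)\phi\rangle=\tfrac12\langle\psi_0,[X_j,[H,X_j]]\psi_0\rangle\le CJ|\Lambda| . \qquad∎
$$

## Appendix A. Proofs of the lemmas in Section 2

*Proof of Lemma 2.1.* Suppose that a site $b$ had an incoming arc $y\to b$ and an outgoing arc $b\to z$. Replacing them by $y\to z$, or deleting both if $y=z$, would lower the cost by (2.1). This proves 1.

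A closed walk of negative length would contain a simple cycle of negative length, and augmenting along this cycle would lower the cost. So shortest distances $\ell_c(x,y)$ exist and are attained on simple paths. Augmenting along such a path gives a flow for $c':=c+\mathbf 1_y-\mathbf 1_x$ of cost $W(c)+\ell_c(x,y)$.

For the converse, put $\chi(p):=\ell_c(x,p)-\ell_c(x,*)$. The forward arcs give $\chi(p')-\chi(p)\le w(p,p')$ for all $p,p'$. The backward arcs force equality on the arcs of $F$. Hence $\sum_pc(p)\chi(p)=W(c)$, and every flow for $c'$ costs at least
$$
\sum_pc'(p)\chi(p)=W(c)+\ell_c(x,y).\qquad∎
$$

*Proof of Lemma 2.3.* Fix an optimal flow $F$ for $c$. The triangle inequality for $\ell_c$ gives
$$
|D_c(x)-D_c(y)|\le\ell_c(x,y)+\ell_c(y,x). \tag{A.1}
$$

**Part 1.** For an arc $x\to y$ of $F$, the right side of (A.1) is at most $w(x,y)-w(x,y)=0$. At least $|\sum_xc(x)|$ arcs of $F$ contain $*$, and $D_c(*)=0$. By Lemma 2.1(1), the sites of slack zero therefore carry at least that many units of charge.

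**Part 2.** Let $b\in\Lambda$ with $c(b)=0$. Take a shortest closed walk through $*$ and $b$, and mark one visit to $b$. By Lemma 2.1(1), a site without charge is entered and left by forward arcs. By (2.1), skipping a visit to such a site strictly shortens the walk. So all unmarked visits are to $\operatorname{supp}c\cup\{*\}$.

Let $y$ and $z$ be the vertices before and after the marked visit. If $y=z=*$, the walk consists of $*\to b\to*$ and a closed walk of non-negative length. Then $D_c(b)\ge f_+(b)+f_-(b)$.

Otherwise, skipping $b$ leaves a closed walk through $*$, $y$ and $z$, whose length is at least $\max\{D_c(y),D_c(z)\}$. By (2.1) there is then $p\in\operatorname{supp}c$ with
$$
D_c(b)\ge D_c(p)+\tfrac12w(b,p).
$$
If $c(b)\neq0$, the same inequality holds with $p=b$. In all cases
$$
e^{-D_c(b)}\le e^{-f_+(b)-f_-(b)}+\sum_{p\in\operatorname{supp}c}e^{-D_c(p)}e^{-w(b,p)/2}.
$$
Summing over $b$ proves 2.

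**Part 3.** Consider first an elementary move $c'=c+\mathbf 1_y-\mathbf 1_x$ with $x,y\in\Lambda$ and $w(x,y)\le w_0$. Such a move changes $W$ by at most $w_0$ at every configuration. Hence
$$
|\ell_{c'}-\ell_c|\le2w_0,\qquad|D_{c'}-D_c|\le4w_0. \tag{A.2}
$$
Let $F'$ be the optimal flow for $c'$ obtained by augmenting $F$ along a shortest simple path $\pi$ from $x$ to $y$. Every vertex $p$ of $\pi$ satisfies
$$
\ell_c(x,p)+\ell_c(p,x)\le\ell_c(x,p)+\ell_c(p,y)+\ell_c(y,x)=\ell_c(x,y)+\ell_c(y,x)\le2w_0. \tag{A.3}
$$

Suppose that $D_c(x)>s+6w_0$. By (A.1)–(A.3), both $D_c$ and $D_{c'}$ exceed $s$ on $\pi$. The residual graphs of $F$ and $F'$ differ only in arcs between vertices of $\pi$. In either graph, a closed walk through $*$ of length at most $s$ visits only vertices of slack at most $s$. It therefore avoids $\pi$, and is a walk of the same length in the other graph. Thus $\{D_c\le s\}=\{D_{c'}\le s\}$.

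A general $\delta$ is a sum of at most $k:=m(2R+1)^d$ elementary moves within $Z$, with $w_0:=\sqrt R+1$. Put $\kappa:=6kw_0$. By (A.2), before each of these moves the slack on $Z$ exceeds $s+\kappa-4(k-1)w_0\ge s+6w_0$. So none of them changes the sublevel set. ∎

## Appendix B. Proof of Proposition 3.2

Fix $s\ge0$. We measure the cluster $\gamma_s$, erase it, and compare energies.

**The operation.** The *label* $\lambda$ of a basis vector with configuration $c$ consists of the set $S_\lambda:=\operatorname{supp}\gamma_s(c)$ and the occupation pattern on this set. Let $\Pi_\lambda$ project onto the basis vectors of $\mathcal H_{\mathcal C}$ with label $\lambda$.

For each site, fix a pattern of charge zero. Let $T_\lambda$ be the product of the unitaries $a+a^*$ over those modes in $S_\lambda$ in which the pattern of $\lambda$ differs from the fixed one. It maps a basis vector with label $\lambda$ and configuration $c$ to one with configuration $c-\gamma_s(c)$, up to sign. It commutes with even operators supported outside $S_\lambda$.

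For a density matrix $\Gamma$ on $\mathcal H_{\mathcal C}$, with expectation $\langle\cdot\rangle$, put
$$
\Gamma'_s:=\sum_\lambda\Pi_\lambda\Gamma\,\Pi_\lambda,\qquad\Gamma_s:=\sum_\lambda T_\lambda\Pi_\lambda\Gamma\,\Pi_\lambda T_\lambda^* .
$$
By (3.1), $\Gamma_s$ is again a density matrix on $\mathcal H_{\mathcal C}$.

**The cost of measuring.** Let $\Theta_Z$ project onto the configurations with $\min_ZD_c\le s+\kappa$. Consider a basis vector outside the range of $\Theta_Z$. The operator $V_Z$ changes its occupation numbers only in $Z$, and it changes its configuration by a neutral $\delta$. By Lemma 2.3(3), the set $\{D_c\le s\}$ is unchanged. This set is disjoint from $Z$, so the label is unchanged as well.

Hence the self-adjoint operator $O_Z:=V_Z-\sum_\lambda\Pi_\lambda V_Z\Pi_\lambda$ satisfies $O_Z=\Theta_ZO_Z\Theta_Z$. Its norm is at most $2\|V_Z\|$. Since $h$ commutes with every $\Pi_\lambda$,
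$$
\operatorname{tr}(\Gamma'_sH')-\langle H'\rangle\le2\sum_Z\|V_Z\|\langle\Theta_Z\rangle\le2J\big\langle\#\{x\in\Lambda:D_c(x)\le s+\kappa\}\big\rangle . \tag{B.1}
$$

**The gain from erasing.** On the range of $\Pi_\lambda$, the unitary $T_\lambda$ lowers $h$ by at least $\Delta'\|\gamma_s\|_1$. Moreover, $\|T_\lambda^*VT_\lambda-V\|\le2J|S_\lambda|\le2J\|\gamma_s\|_1$. Therefore
$$
\operatorname{tr}(\Gamma_sH')-\operatorname{tr}(\Gamma_s'H')\le-(\Delta'-2J)\langle\|\gamma_s\|_1\rangle. \tag{B.2}
$$

**Averaging.** By Lemma 2.3(2),
$$
\int_0^\infty e^{-s}\,\#\{x\in\Lambda:D_c(x)\le s+\kappa\}\,ds\le e^\kappa\sum_{x\in\Lambda}e^{-D_c(x)}\le e^\kappa\big(K\mathcal N(c)+z_f\big).
$$
Add (B.1) and (B.2) and integrate against $e^{-s}ds$. With $C_0:=2+2e^\kappa K$ this gives
$$
(\Delta'-C_0J)\langle\mathcal N\rangle-C_0Jz_f\;\le\;\int_0^\infty e^{-s}\big(\langle H'\rangle-\operatorname{tr}(\Gamma_sH')\big)\,ds. \tag{B.3}
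$$
Since $\operatorname{tr}(\Gamma_sH')\ge E'$ and $\Gamma$ is arbitrary, (3.2) follows.

**Positive temperature.** Let $\Gamma$ be the Gibbs state, and let $\sigma_s$ be the Shannon entropy of the label. The von Neumann entropy $\mathsf S$ does not decrease under $\Gamma\mapsto\Gamma'_s$. By concavity and unitary invariance, $\mathsf S(\Gamma_s)\ge\mathsf S(\Gamma_s')-\sigma_s$. The Gibbs variational principle thus gives
$$
\langle H'\rangle-\operatorname{tr}(\Gamma_sH')\le\beta^{-1}\sigma_s .
$$

A label specifies, for each site $x$, whether $x\in S_\lambda$ and, if so, one of at most $2^m$ patterns. Let $p_x$ be the probability that $x\in S_\lambda$. Subadditivity of the entropy gives $\sigma_s\le\sum_x\varphi(p_x)$, where $\varphi(p):=p\log(e2^m/p)$.

The function $\varphi$ is concave and increasing on $[0,2^m]$, and $\sum_xp_x\le\langle\|\gamma_s\|_1\rangle\le m|\Lambda|$. Jensen's inequality in $x$ and $s$ therefore yields
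$$
\int_0^\infty e^{-s}\sigma_s\,ds\le|\Lambda|\,\varphi\big(\langle\mathcal N\rangle/|\Lambda|\big).
$$
Inserting this into (B.3) proves (3.3). ∎

## Appendix C. Proofs related to the polarization operator

*Proof of Lemma 4.2.* We first verify (3.1) on the neutral configurations, for any prohibitive costs and for
$$
h(c)=\sum_xu_x(c(x))+\varepsilon Y_1(c).
$$
By Lemma 2.3(1), each arc of $F(c)$ has both ends in $\{D_c\le s\}$ or both ends outside. The arcs inside form a flow for $\gamma_s(c)$. Hence $\gamma_s(c)$ is neutral, and by Lemma 2.1(1) there are $\frac12\|\gamma_s(c)\|_1$ such arcs.

The remaining arcs form an optimal flow for $c-\gamma_s(c)$, since otherwise $F(c)$ could be improved. By uniqueness they form $F(c-\gamma_s(c))$. Thus erasing $\gamma_s(c)$ changes $Y_1$ by at most $\frac r2\|\gamma_s(c)\|_1$, and (3.1) holds with $\Delta'=\Delta/2$. Since $\Delta'-C_0J\ge C_0J$, inequality (3.2) gives
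$$
\langle\mathcal N\rangle_\psi\le z_f. \tag{C.1}
$$

Now choose
$$
f_+(x)=M+\tfrac12w(o,x),\qquad f_-(x)=M-\tfrac14w(o,x).
$$
For large $M$ these are prohibitive reservoir costs, and $z_f\le Ke^{-2M}$. Consider the closed walk that goes from $*$ to $o$, then along a shortest path to $x$, and then back to $*$. It shows that
$$
D_c(x)\le2M+\ell_c(o,x)-\tfrac14w(o,x).
$$
So (C.1) bounds the expectation of $\sum_{x\in\operatorname{supp}c}e^{w(o,x)/4-\ell_c(o,x)}$ by $K$. Exchanging $f_+$ and $f_-$ gives the same bound with $\ell_c(x,o)$.

Finally, an arc $x\to o$ of $F(c)$ has multiplicity at most $m$, and it implies $\ell_c(o,x)\le-w(o,x)$. Since $|x-o|\le2e^{w(o,x)}$, the arcs ending at $o$ have expected total length at most $2mK$. Summing over $o$ bounds $\langle Y_j\rangle_\psi$. ∎

*Proof of Lemma 4.3.* Fix $o\in Z$ and put
$$
k:=m(2\rho+1)^d,\qquad w_0:=\sqrt\rho+1,\qquad b_0:=(2k+2)w_0\le C(1+\rho)^{d+1/2}.
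$$
Let $\xi(c)$ be the maximum of $\rho+1$ and of the distances $|x-o|$ over all $x\in\operatorname{supp}c$ with $\min\{\ell_c(o,x),\ell_c(x,o)\}\le b_0$. By Lemma 4.2,
$$
\big\langle e^{\sqrt\xi/4}\big\rangle_\psi\le e^{\sqrt{\rho+1}/4}+2Ke^{b_0}. \tag{C.2}
$$

Pass from $c$ to $c+\delta$ by at most $k$ elementary moves within $Z$. By Lemma 2.1(2) and uniqueness, each move changes the optimal flow by an augmentation along a shortest simple path between two points of $Z$. This path avoids $*$, because both flows do.

We claim that all these paths stay within distance $\xi(c)$ of $o$. Let $p\notin Z$ be a vertex of one of them. Then $c(p)\ne0$, since the moves do not change the charge at $p$, and an uncharged vertex could be skipped by (2.1). Let $x\in Z$ be the starting point of the path and $c'$ the configuration before the move. By (A.3),
$$
\min\{\ell_{c'}(x,p),\ell_{c'}(p,x)\}\le w_0 .
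$$
By (A.2), replacing $c'$ by $c$ increases these distances by at most $2kw_0$. Replacing $x$ by $o$ increases them by at most $w_0$. Hence $|p-o|\le\xi(c)$, as claimed.

An augmentation changes $Y_j$ by the sum of the $j$-th components of those steps of the path that cover a distance of at most $r$. This holds for forward and backward arcs alike. There are two cases.

- If $\xi(c)\le r/2$, every step counts. Since $r<L/2$, the displacements telescope, and so $g_{j,\delta}(c)=0$.
- If $\xi(c)>r/2$, each path has at most $(2\xi+1)^d$ steps. So $|g_{j,\delta}(c)|\le k\big(r(2\xi+1)^d+\rho\big)\le Ck\,\xi^{d+1}$.

For $\xi>r/2$ we have $\xi^{2d+2}\le Ce^{\sqrt\xi/4}e^{-\sqrt r/8}$, because $\frac1{4\sqrt2}>\frac18$. Therefore
$$
\|g_{j,\delta}\psi\|^2\le Ck^2e^{-\sqrt r/8}\big\langle e^{\sqrt\xi/4}\big\rangle_\psi .
$$
There are at most $(4m+1)^{(2\rho+1)^d}$ choices of $\delta$. Together with (C.2) this proves (4.1).

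For (4.2), write $A=\sum_\delta A_\delta$, where $A_\delta$ changes the configuration by $\delta$. The $A_\delta$ are the Fourier coefficients of the function $\vartheta\mapsto e^{\mathrm i\sum_x\vartheta_xq_x}A\,e^{-\mathrm i\sum_x\vartheta_xq_x}$, so $\|A_\delta\|\le\|A\|$. Only neutral $\delta$ supported in $Z$ with $|\delta|\le2m$ occur. The claim follows from
$$
\big([Y_j,A]-[X_j,A]\big)\psi=\sum_\delta A_\delta\,g_{j,\delta}\,\psi .\qquad∎
$$
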